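\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\Sch}{\mathscr S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cO}{\mathcal O}
\newcommand{\Op}{\mathrm{Op}}

\begin{document}

\title[Long-range scattering for arbitrary real symbols]{Long-range scattering for constant coefficient operators with arbitrary real symbol}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $H=P(D)+V$, where $P$ is any real polynomial depending on all the variables and $V$ is a smooth potential decaying at an arbitrarily small power rate. We prove that the modified wave operators exist and are asymptotically complete. H\"ormander's long-range completeness theorem requires $P$ to be elliptic, whereas here the energy surfaces may be unbounded and the group velocity may tend to zero along each of them. The main step is the construction of a Lipschitz escape function at all but finitely many energies. It yields a limiting absorption principle and a uniform in time Sobolev bound, which prevents the potential from driving a solution to infinite frequency.
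\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This work describes the large time behavior of the solutions of
\begin{equation}\label{eq.main}
\begin{cases}
i\p_tu=Hu,\qquad H=H_0+V(x),\quad H_0=P(D),\\
u(0)=u_0\in L^2(\R^n),
\end{cases}
\end{equation}
where $P$ is a real polynomial and $V$ is a real potential. We impose two conditions.
\begin{itemize}
\item[(H1)] (\emph{Dependence on all the variables}.) If $\eta\in\R^n$ and $\eta\cdot\nabla P\equiv0$, then $\eta=0$.
\item[(H2)] (\emph{Long-range decay}.) For some $\mu>0$ and all $\alpha$, $|\p^\alpha V(x)|\le C_\alpha\la x\ra^{-\mu-|\alpha|}$.
\end{itemize}
Condition (H1) cannot be dropped (see Remark \ref{rem.H1}).

Non-elliptic symbols are common in anisotropic wave propagation. Examples are the Zakharov--Kuznetsov symbol $\xi_1|\xi|^2$ and the symbol $\xi_1^2-\xi_2^2$ of wave packets on deep water. For such symbols the conservation of energy does not bound the frequency. For a general polynomial there is a second difficulty: the group velocity $\nabla P$ can tend to zero at infinity on \emph{every} level set of $P$ (see Subsection \ref{sub.toy}). A wave might then remain near the origin while the force $-\nabla V$ pushes it to ever higher frequencies. We show that this does not happen, and that the solutions orthogonal to the eigenfunctions are asymptotically free, up to a phase correction.

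The correction is the one of Dollard \cite{Do} and Buslaev--Matveev \cite{BM}. Set
\begin{equation}\label{eq.S}
S_0(t,\xi)=tP(\xi),\qquad S_{j+1}(t,\xi)=tP(\xi)+\int_0^tV(\nabla_\xi S_j(t',\xi))\,dt',
\end{equation}
fix an integer $J\ge0$ with $(J+1)\mu>1$, and put $S=S_J$.

\vspace{2mm}

Long-range scattering for the Laplacian is well understood (see \cite{DG}). For general $P(D)$, H\"ormander \cite{H76} constructed modified wave operators without assuming ellipticity, under a generic nondegeneracy condition on the Hessian of $P$. Their completeness is proved in \cite[Chapter XXX]{Ho} for elliptic $P$. For short-range perturbations, the theory of Agmon and H\"ormander (\cite{AH}, \cite[Chapter XIV]{Ho}) covers the simply characteristic polynomials, namely those with $\sum_\alpha|\p^\alpha P|\le C(1+|P|+|\nabla P|)$. Time-dependent methods treat symbols with $|P(\xi)|\to\infty$, in the short-range \cite{Sim} and in the long-range case \cite{Mu84}, and also lattice operators \cite{Ta}. In all these completeness results the group velocity is bounded from below on the energy surfaces under consideration. Muthuramalingam \cite{Mu94} conjectured that for the short-range potentials $\la x\ra^{-\mu}$, $\mu>1$, the restrictions on the polynomial are unnecessary. To the best of our knowledge, for long-range potentials no completeness theorem is known without a lower bound on the group velocity.

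\vspace{2mm}

Our main result gives completeness for all symbols satisfying (H1) and all decay rates. We denote by $\mathcal H_c$ the orthogonal complement of the eigenfunctions of $H$.

\begin{theorem}\label{thm.AC}
Assume \textup{(H1)} and \textup{(H2)}. Then the strong limits
\[
\Omega_\pm=\lim_{t\to\pm\infty}e^{itH}e^{-iS(t,D)}
\]
exist on $L^2(\R^n)$. They are isometries, they satisfy $e^{-itH}\Omega_\pm=\Omega_\pm e^{-itH_0}$, and
\[
\operatorname{Ran}\Omega_\pm=\mathcal H_c .
\]
\end{theorem}

Unlike \cite[Chapter XXX]{Ho}, we consider only perturbations by smooth potentials. The gain is in the class of symbols. Theorem \ref{thm.AC} is deduced from the following estimates.

\begin{theorem}\label{thm.LAP}
Assume \textup{(H1)} and \textup{(H2)}. There are a finite set $\cT\subset\R$, depending only on $P$, and a number $\beta>0$ with the following properties.
\begin{itemize}
\item[(i)] Every compact subset of $\R\setminus\cT$ contains finitely many eigenvalues of $H$, counted with multiplicity. Thus $\cO=\R\setminus(\cT\cup\sigma_p(H))$ is open and has countable complement.
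\item[(ii)] For every compact $I\subset\cO$ and every $s>1/2$,
\[
\sup_{E\in I,\ 0<\eps\le1}\big\|\la x\ra^{-s}\la D\ra^{-s}(H-E\mp i\eps)^{-1}\la D\ra^{-s}\la x\ra^{-s}\big\|<\infty .
\]
In particular, $H$ has no singular continuous spectrum.
\item[(iii)] If $u_0=\varphi(H)f$ with $\varphi\in C_c^\infty(\cO)$ and $f\in\Sch$, then the solution of \eqref{eq.main} satisfies $\sup_{t\in\R}\|\la D\ra^\beta u(t)\|<\infty$.
\end{itemize}
\end{theorem}

The set $\cT$ comes from a geometric statement, which is valid for every real polynomial.

\begin{theorem}\label{thm.field}
Let $P$ be a real polynomial on $\R^n$. There is a finite set $\cT\subset\R$ such that every compact $I\subset\R\setminus\cT$ admits a constant $C$ with the following property. For each $E\in I$ there is a vector field $v:\R^n\to\R^n$ such that, for all $\xi,\eta\in\R^n$,
\begin{equation}\label{eq.field}
|v(\xi)|\le C\la\xi\ra,\qquad |v(\xi)-v(\eta)|\le C|\xi-\eta|,\qquad |v(\xi)\cdot\nabla P(\xi)-1|\le C|P(\xi)-E| .
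\end{equation}
\end{theorem}

By \eqref{eq.field}, $x\cdot v(\xi)$ is an escape function. On the surface $\{P=E\}$ its derivative along the Hamilton flow of $P+V$ is $1+O(\la x\ra^{-\mu})$, however slowly $x$ moves. Conjugate operators of this form were built from stratifications by G\'erard and Nier \cite{GN}, in a setting with compact energy surfaces. Lipschitz vector fields adapted to algebraic sets go back to Mostowski \cite{Mos}. We obtain $v$ in a different way. The finiteness principle of Fefferman and Shvartsman \cite{FS} reduces the problem to configurations of $2^n$ points, and there $v$ is found by differentiating a semialgebraic family of putative counterexamples with respect to $E$.

Since $v$ is only Lipschitz, we can commute with $v(D)\cdot x$ only once. As in Lavine's work on the Laplacian \cite{La}, this suffices, and we use a Riccati-type variant of Mourre's differential inequality \cite{Mo}. The resulting estimate expresses the bound $\la x\ra\la\xi\ra\gtrsim|t|$, which narrowly fails to control the frequency. The missing gain comes from an uncertainty principle implied by (H1). Once the frequency is bounded, we compare $H$ locally in frequency with an operator whose waves all travel in one direction. That completeness is a question of boundedness of the momentum was observed, in the short-range case, by Muthuramalingam \cite{Mu92}.

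\vspace{2mm}

Section \ref{sec.pre} collects the results that we quote. Section \ref{sec.class} discusses a model symbol and proves the uncertainty principle. Theorems \ref{thm.field}, \ref{thm.LAP} and \ref{thm.AC} are proved in Sections \ref{sec.field}, \ref{sec.LAP} and \ref{sec.AC}, respectively. Section \ref{sec.fut} lists some open questions, and three technical lemmas are deferred to the appendix.

\medskip
\textbf{Notation.} We write $D=-i\nabla$, $\la y\ra=(1+|y|^2)^{1/2}$, and $\Sch$ for the Schwartz space. The symbol $\|\cdot\|$ denotes the $L^2$ norm or the operator norm on $L^2$, and $(\cdot,\cdot)$ is antilinear in the first entry. We set $R(z)=(H-z)^{-1}$. The operator $H$ is self-adjoint on the natural domain of $H_0$, since $V$ is bounded. Finally, $a\lesssim b$ means $a\le Cb$, and $a\approx b$ means $a\lesssim b\lesssim a$.

\section{Preliminaries}\label{sec.pre}

\subsection{The scattering calculus}
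A symbol $q$ has \emph{order} $(a,b)$ if
\[
|\p_x^\alpha\p_\xi^{\alpha'} q|\le C_{\alpha\alpha'}\la x\ra^{a-|\alpha|}\la\xi\ra^{b-|\alpha'|}.
\]
We denote by $\Op(q)$ its left quantization, and by $H^{a,b}$ the space with norm $\|u\|_{a,b}=\|\la x\ra^a\la D\ra^bu\|$. An operator of order $(a,b)$ maps $H^{a',b'}$ to $H^{a'-a,b'-b}$. The commutator of operators of orders $(a,b)$ and $(a',b')$ has order $(a+a'-1,b+b'-1)$ (see \cite[Section 18.5]{Ho}). The spaces $H^{a,b}$ form a complex interpolation scale (see \cite[Section 4.1]{ABG}), and in particular
\begin{equation}\label{eq.interp}
\|u\|_{(1-\tau)a+\tau a',\,(1-\tau)b+\tau b'}\lesssim\|u\|_{a,b}^{1-\tau}\|u\|_{a',b'}^\tau,\qquad 0\le\tau\le1 .
\end{equation}
Let $\Lambda\ge1$ be the self-adjoint operator with domain $H^{1,1}$ and $\|\Lambda u\|=\|u\|_{1,1}$. Its inverse is compact. By interpolation and duality, $\|\Lambda^su\|\approx\|u\|_{s,s}$ for $|s|\le1$.

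\subsection{Semialgebraic functions}
We use the following standard facts (see \cite{BCR,vdD}).
\begin{itemize}
\item[(a)] Sets defined from semialgebraic sets by first order formulas are semialgebraic. A semialgebraic subset of $\R$ is finite or contains an interval.
\item[(b)] A semialgebraic family of nonempty sets has a semialgebraic selection.
\item[(c)] Given a semialgebraic function, its domain has a finite cylindrical decomposition into cells on each of which the function is $C^1$ and has constant sign ($+$, $-$ or $0$).
\item[(d)] A semialgebraic function of $L\in(1,\infty)$ either vanishes for large $L$ or is asymptotic to $cL^r$, with $c\neq0$ and $r\in\mathbb Q$.
\end{itemize}

\subsection{Lipschitz selections}
The following is the finite-dimensional case of \cite[Theorem 1.1]{FS}.

\begin{theorem}[Fefferman--Shvartsman]\label{thm.FS}
Let $M$ be a metric space and, for $\xi\in M$, let $\mathcal F(\xi)\subset\R^n$ be nonempty, compact and convex. Suppose that on every subset of $M$ with at most $2^n$ points there is an $L$-Lipschitz map $w$ with $w(\xi)\in\mathcal F(\xi)$. Then there is a $C_nL$-Lipschitz map $v:M\to\R^n$ with $v(\xi)\in\mathcal F(\xi)$ for all $\xi\in M$.
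\end{theorem}

\section{The class of operators}\label{sec.class}

\subsection{The toy model}\label{sub.toy}
On $\R^3$ consider
\[
P(\xi)=q(\xi)^2+\xi_1,\qquad q(\xi)=\xi_1\xi_3-\xi_2,\qquad \nabla P=(1+2q\xi_3,\,-2q,\,2q\xi_1).
\]
This symbol satisfies (H1). Given any $E$, follow the curve on which $\xi_3=r$, $q=-1/(2r)$ and $\xi_1=E-1/(4r^2)$. There $P=E$ and $\nabla P=(0,1/r,-\xi_1/r)$, which tends to zero as $r\to\infty$. So there is no minimal velocity at any energy.

On the other hand, the Lipschitz field $v=(1,\xi_3,0)$ satisfies $v\cdot\nabla P=1$. Along the Hamilton flow of $P+V$ we have
\[
\frac d{dt}(x_1+x_2\xi_3)=1-x_2\p_3V=1+O(\la x\ra^{-\mu}).
\]
Theorem \ref{thm.field} provides a substitute for this explicit field.

\subsection{The general case}
Condition (H2) persists when $\mu$ is decreased, so we may assume $J\mu<1<(J+1)\mu$. From now on
\[
\nu=\min\{\mu,\,1,\,(J+1)\mu-1\},\qquad\theta=\nu/2 .
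\]

\begin{remark}\label{rem.H1}
Let $P=\xi_1^2$ on $\R^2$, and let $0\ne V\in C_c^\infty$ be nonpositive. The bottom of the spectrum of $D_1^2+V(\cdot,x_2)$ is a continuous, compactly supported, nonzero function of $x_2$, and it is a smooth eigenvalue wherever it is negative. Hence $H$ has absolutely continuous spectrum below zero, and Theorem \ref{thm.AC} fails.
\end{remark}

Under (H1), a state of bounded energy and high frequency must be spread out in space.

\begin{lemma}\label{lem.unc}
There is $\delta\in(0,1]$ such that, for $u$ in the domain of $H_0$,
\begin{equation}\label{eq.unc}
\|u\|_{-1,\delta}\lesssim\|\la H_0\ra u\| .
\end{equation}
Moreover, for $0<\gamma\le\sigma:=\theta\delta/(1+\delta)$,
\begin{equation}\label{eq.unc2}
\|\la x\ra^{-\theta}u\|\lesssim\|\la H_0\ra u\|^{1-\gamma}\|\Lambda^{-1}u\|^\gamma .
\end{equation}
In particular, $V(H_0+i)^{-1}$ is compact.
\end{lemma}

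\begin{proof}
Let $m=\deg P$ and $\widetilde P=\sum_\alpha|\p^\alpha P|\gtrsim1$. On the finite-dimensional span of the polynomials $\p^\alpha P$, the translation $T_\xi=e^{\xi\cdot\nabla}$ has norm $\lesssim\widetilde P(\xi)$, and
\[
\xi\cdot\nabla=\sum_{j=1}^m\frac{(-1)^{j-1}}j(T_\xi-1)^j .
\]
The polynomial $\xi\cdot\nabla P$ has norm $\gtrsim|\xi|$ by (H1). Therefore $\widetilde P(\xi)\gtrsim\la\xi\ra^{1/m}$.

Let $Q$ be a unit cube with center $\xi_Q$, so that $\sup_Q|P|\approx\widetilde P(\xi_Q)$. The Remez-type inequality of \cite{BG} gives
\[
|\{\xi\in Q:|P(\xi)|\le\lambda\}|\lesssim(\lambda/\widetilde P(\xi_Q))^{1/m}.
\]
Choose $r\in(2,\infty)$ so large that multiplication by a function in $L^r(Q)$ maps $H^1(Q)$ to $L^2(Q)$. Taking $\lambda=\widetilde P(\xi_Q)^{1/2}$ we find $\|\la P\ra^{-1}\|_{L^r(Q)}\lesssim\la\xi_Q\ra^{-\delta}$ for some $\delta\in(0,1]$. Summing over a tiling by unit cubes gives $\|\la\xi\ra^\delta\la P\ra^{-1}h\|\lesssim\|h\|_{H^1}$. Thus $\la D\ra^\delta\la H_0\ra^{-1}\la x\ra^{-1}$ is bounded, and \eqref{eq.unc} follows by taking the adjoint.

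By \eqref{eq.interp},
\[
\|u\|_{-\theta,0}\lesssim\|u\|^{1-\theta}\|u\|_{-1,0}^\theta,\qquad
\|u\|_{-1,0}\lesssim\|u\|_{-1,\delta}^{1/(1+\delta)}\|u\|_{-1,-1}^{\delta/(1+\delta)} .
\]
This proves \eqref{eq.unc2} for $\gamma=\sigma$. Smaller $\gamma$ are allowed because $\|\Lambda^{-1}u\|\le\|\la H_0\ra u\|$. The last claim follows from \eqref{eq.unc2} and the compactness of $\Lambda^{-1}$.
\end{proof}

\section{The escape function}\label{sec.field}

\subsection{Derivatives with respect to a parameter}
We begin with an elementary property of semialgebraic functions.

\begin{lemma}\label{lem.log}
Let $U$ be an open interval and let $\phi:U\times(1,\infty)\to\R$ be semialgebraic. There are a nonempty open interval $U'\subset U$ and $L_0>1$ such that $\phi$ is $C^1$ on $U'\times(L_0,\infty)$ and, for every $E\in U'$,
\[
\p_E\phi(E,L)=O(|\phi(E,L)|)\quad\text{as }L\to\infty .
\]
\end{lemma}

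\begin{proof}
By (c), after shrinking $U$, the function $\phi$ is $C^1$ on some strip $U\times(L_0,\infty)$ and vanishes there either identically or nowhere. Only the second case needs an argument. Set $g=\p_E\phi/\phi$. The set of those $E$ for which $g(E,L)$ is unbounded as $L\to\infty$ is semialgebraic, so it suffices to show that it contains no interval.

Suppose it does. By (d), for each $E$ in that interval there is an integer $k>L_0$ such that $|g(E,L)|\ge L^{1/k}$ for all $L\ge k$. This condition is closed in $E$. By Baire's theorem, a single $k$ works on some $[E_1,E_2]$ with $E_1<E_2$. Then $g$ has constant sign on $[E_1,E_2]\times[k,\infty)$, and
\[
\Big|\log\frac{\phi(E_2,L)}{\phi(E_1,L)}\Big|\ge(E_2-E_1)L^{1/k},\qquad L\ge k .
\]
This contradicts (d), applied to the quotient.
\end{proof}

\subsection{Construction of the vector field}

\begin{proof}[Proof of Theorem \ref{thm.field}]
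For $E\in\R$ and $L\ge1$ consider the compact convex sets
\[
\mathcal F_{E,L}(\xi)=\big\{w\in\R^n:\ |w|\le L\la\xi\ra,\ \ |w\cdot\nabla P(\xi)-1|\le L|P(\xi)-E|\big\}.
\]
Let $N=2^n$. Call a tuple of points $(\xi^1,\dots,\xi^N)$ \emph{$(E,L)$-admissible} if there are $w^i\in\mathcal F_{E,L}(\xi^i)$ with $|w^i-w^j|\le L|\xi^i-\xi^j|$ for all $i,j$. This is a semialgebraic condition on $(E,L,\xi^1,\dots,\xi^N)$, and it persists when $L$ increases. Define
\[
\ell(E)=\inf\{L\ge1:\ \text{every tuple is $(E,L)$-admissible}\}\in[1,\infty].
\]

We claim that the semialgebraic set $\{\ell=\infty\}$ is finite. If not, it contains an open interval $U$. By (b), there are semialgebraic maps $\xi^i:U\times(1,\infty)\to\R^n$ such that the tuple $(\xi^i(E,L))_i$ is never $(E,L)$-admissible. Apply Lemma \ref{lem.log} successively to the components of $\xi^i$, to the components of $\xi^i-\xi^j$, and to the functions $P(\xi^i)-E$. Fix $E$ in the last interval so obtained, and put $w^i=\p_E\xi^i(E,L)$. There is $C$ such that, for all large $L$,
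\begin{gather*}
|w^i|\le C|\xi^i|,\qquad|w^i-w^j|\le C|\xi^i-\xi^j|,\\
|w^i\cdot\nabla P(\xi^i)-1|=|\p_E(P(\xi^i)-E)|\le C|P(\xi^i)-E| .
\end{gather*}
So the tuple is $(E,L)$-admissible for large $L$. This contradiction proves the claim.

By (c), there is a finite set $\cT$ outside which $\ell$ is finite and continuous. Given a compact $I\subset\R\setminus\cT$, take $L>\max_I\ell$. For $E\in I$ every tuple is $(E,L)$-admissible, and in particular each $\mathcal F_{E,L}(\xi)$ is nonempty. Theorem \ref{thm.FS}, with $M=\R^n$, now gives a field $v$ satisfying \eqref{eq.field}.
\end{proof}

\begin{remark}\label{rem.crit}
By \eqref{eq.field}, $\la\xi\ra|\nabla P(\xi)|\ge1/C$ whenever $P(\xi)\in I$. Thus $\cT$ contains the critical values of $P$. It also contains the asymptotic critical values, whose finiteness is known from \cite{KOS}.
\end{remark}

\section{The limiting absorption principle}\label{sec.LAP}

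In this section $\cT$ is the set given by Theorem \ref{thm.field}.

\subsection{The commutator estimate}

\begin{proposition}\label{prop.key}
Let $I\subset\R\setminus\cT$ be compact and let $z=E+i\eps$, with $E\in I$ and $0<\eps\le1$. For $f,g\in H^{1,1}$ put $u=R(z)f$ and $w=R(\bar z)g$. Then, uniformly in $z$,
\begin{equation}\label{eq.key}
|(w,u)|\lesssim\|w\|\big(\|\Lambda f\|+\|\la x\ra^{-\theta}u\|\big)+\|u\|\big(\|\Lambda g\|+\|\la x\ra^{-\theta}w\|\big).
\end{equation}
\end{proposition}

\begin{proof}
By density we may take $f,g\in\Sch$. Then $u,w\in\Sch$ by Lemma \ref{lem.Sch}. Let $v$ be the field of Theorem \ref{thm.field} at the energy $E$, and set
\[
A=v(D)\cdot x,\qquad A^*=x\cdot v(D)=A+i(\operatorname{div}v)(D).
\]
By \eqref{eq.field} we have $\|Ah\|+\|A^*h\|\lesssim\|\Lambda h\|$ and
\[
i[H_0,A]=(v\cdot\nabla P)(D)=1+a(D)(H_0-E),\qquad\|a\|_{L^\infty}\le C .
\]
Moreover $(w,[H,A]u)=(A^*g,u)-(w,Af)$ and $(H_0-E)u=f+i\eps u-Vu$. Hence
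\[
(w,u)=i(A^*g,u)-i(w,Af)-(w,a(D)(f+i\eps u-Vu))-i(w,[V,A]u).
\]
Since $\eps\|u\|\le\|f\|$, the first three terms are bounded as required. For the last one write $V=V_1V_2$, with $V_2=\la x\ra^{-\theta}$. Both factors have order $(-\theta,0)$, and
\[
[V,A]=[V_1,A]V_2+V_1[V_2,A].
\]
The two commutators on the right are bounded by Lemma \ref{lem.comm}, uniformly for $E\in I$. This gives \eqref{eq.key}.
\end{proof}

\subsection{Resolvent bounds}

\begin{proof}[Proof of Theorem \ref{thm.LAP}\textup{(i)}]
Let $I\subset\R\setminus\cT$ be compact, let $E\in I$, and let $\Pi_E$ be the orthogonal projection onto $\ker(H-E)$. Then $\eps R(E\pm i\eps)\to\pm i\Pi_E$ strongly as $\eps\to0$. Multiply \eqref{eq.key} by $\eps^2$, take $g=f$, and let $\eps\to0$. We obtain $\|\Pi_Ef\|\lesssim\|\la x\ra^{-\theta}\Pi_Ef\|$, which extends by density to all $f\in L^2$. By \eqref{eq.unc2}, every eigenfunction $\phi$ with eigenvalue in $I$ satisfies $\|\phi\|\lesssim\|\Lambda^{-1}\phi\|$. As $\Lambda^{-1}$ is compact, there is no infinite orthonormal family of such eigenfunctions.
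\end{proof}

The next proposition contains Theorem \ref{thm.LAP}(ii), because the bound there for one value of $s$ implies it for all larger ones.

\begin{proposition}\label{prop.Holder}
Let $0<\kappa\le\sigma/2$, $s=\frac12+\kappa$, and $F(z)=\Lambda^{-s}R(z)\Lambda^{-s}$. If $I\subset\cO$ is a compact interval, then $F(E+i\eps)$ is bounded for $E\in I$ and $0<\eps\le1$. The limit $F(E+i0)$ exists in norm, uniformly on $I$, and is H\"older continuous of order $\kappa$.
\end{proposition}

\begin{proof}
Let $z=E+i\eps$ and $M=M(\eps)=1+\|F(z)\|$. Let $\Pi$ be the spectral projection of $\Lambda$ on $[1,1/\eps]$. Suppose that $\|\Lambda^sh\|\le1$ and $\zeta\in\{z,\bar z\}$. Then
\[
\|R(\zeta)h\|^2=\eps^{-1}\operatorname{Im}(h,R(z)h)\le M/\eps,\qquad\|\Lambda^{-1}R(\zeta)h\|\le M,
\]
and consequently $\|\la H_0\ra R(\zeta)h\|\lesssim(M/\eps)^{1/2}$. By \eqref{eq.unc2} with $\gamma=2\kappa$,
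\[
\|\la x\ra^{-\theta}R(\zeta)h\|\lesssim M^{1/2+\kappa}\eps^{\kappa-1/2}.
\]
These bounds apply to $\Pi h$ as well. In addition,
\[
\|\Lambda\Pi h\|\le\eps^{\kappa-1/2},\qquad\|R(\zeta)(1-\Pi)h\|\le\eps^{\kappa-1/2}.
\]

Now let $\|\Lambda^sf\|,\|\Lambda^sg\|\le1$. In $(g,R(z)^2f)=(R(\bar z)g,R(z)f)$, split $f$ and $g$ by means of $\Pi$. Use \eqref{eq.key} for the pair $\Pi f,\Pi g$, and the Cauchy--Schwarz inequality for the other terms. Since $F'(z)=\Lambda^{-s}R(z)^2\Lambda^{-s}$, this gives
\begin{equation}\label{eq.Ric}
\|F'(z)\|\le C_1M^{1+\kappa}\eps^{\kappa-1}.
\end{equation}
The function $M$ is locally Lipschitz, with $|M'|\le\|F'\|$ almost everywhere. Integrating, we find
\[
M(\eps)^{-\kappa}\ge M(\eps_0)^{-\kappa}-C_1\eps_0^\kappa,\qquad0<\eps\le\eps_0\le1 .
\]

For fixed $h$, the function $E\mapsto\|\eps R(E+i\eps)h\|$ is continuous. It decreases to zero on $I$ as $\eps\downarrow0$, because $I$ contains no eigenvalue. By Dini's theorem and the compactness of $\Lambda^{-s}$, we have $\eps M(\eps)\to0$ uniformly on $I$. So we can fix $\eps_0$ with $M(\eps_0)^{-\kappa}\ge2C_1\eps_0^\kappa$ for all $E\in I$. Then $M(\eps)^{-\kappa}\ge C_1\eps_0^\kappa$ for $\eps\le\eps_0$, and $F$ is bounded.

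Now \eqref{eq.Ric} reads $\|F'(z)\|\lesssim\eps^{\kappa-1}$. This gives the boundary values. Their H\"older continuity follows by joining $E$ to $E'$ through $E+i|E-E'|$ and $E'+i|E-E'|$.
\end{proof}

\subsection{The Sobolev bound}

\begin{proposition}\label{prop.smooth}
There is $\beta\in(0,1/2]$ such that, if $\varphi\in C_c^\infty(\cO)$, $f\in\Sch$ and $\psi_t=e^{-itH}\varphi(H)f$, then
\begin{equation}\label{eq.smooth}
\int_\R\|\psi_t\|_{-\frac{1+\nu}2,\,\beta-\frac12}^2\,dt<\infty .
\end{equation}
\end{proposition}

\begin{proof}
For $\tau>0$ define
\[
s=\frac{1+\tau\delta}{2(1-\tau)},\qquad\kappa=s-\frac12,\qquad\beta=\frac{\tau\delta}2 .
\]
Fix $\tau$ so small that $\kappa\le\sigma/2$ and $\tau\delta+2\tau\le\nu$. By Stone's formula,
\[
\Lambda^{-s}\psi_t=\frac1{2\pi i}\int e^{-itE}\varphi(E)\big(F(E+i0)-F(E+i0)^*\big)\Lambda^sf\,dE .
\]
By Proposition \ref{prop.Holder}, this is the Fourier transform of a compactly supported $C^\kappa$ function with values in $L^2$. Such a function belongs to $H^{\kappa'}(\R;L^2)$ for all $\kappa'<\kappa$. Hence
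\begin{equation}\label{eq.time}
\int_\R\la t\ra^{2\kappa'}\|\psi_t\|_{-s,-s}^2\,dt<\infty,\qquad\kappa'<\kappa .
\end{equation}

By \eqref{eq.unc}, $\|\psi_t\|_{-1,\delta}$ is bounded in $t$. Interpolate between $(-s,-s)$ and $(-1,\delta)$, with weights $1-\tau$ and $\tau$. The resulting indices are $(-\frac{1+\tau\delta+2\tau}2,\,\beta-\frac12)$, so
\[
\|\psi_t\|_{-\frac{1+\nu}2,\,\beta-\frac12}^2\lesssim\|\psi_t\|_{-s,-s}^{2(1-\tau)} .
\]
By H\"older's inequality and \eqref{eq.time}, the right side is integrable provided that $2\kappa'(1-\tau)>\tau$. This can be arranged, because $2\kappa(1-\tau)=\tau+\tau\delta>\tau$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.LAP}\textup{(iii)}]
Since $\nabla V$ is bounded, $e^{-itH}$ acts on $H^{0,1}$ with norm $O(\la t\ra)$. So $\varphi(H)$ preserves $H^{0,1}$, and $\psi_t\in C(\R;H^{0,1})$. Differentiating in the interaction picture,
\[
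\frac d{dt}\|\la D\ra^\beta\psi_t\|^2=(\psi_t,i[V,\la D\ra^{2\beta}]\psi_t).
\]
The commutator has order $(-1-\nu,2\beta-1)$. Hence the right side is integrable in time by \eqref{eq.smooth}.
\end{proof}

\section{Asymptotic completeness}\label{sec.AC}

Replacing $(P,V)$ by $(-P,-V)$ turns $S(t,\xi)$ into $S(-t,\xi)$. So it is enough to consider $t\to+\infty$.

\subsection{A one-way model}\label{sub.model}
Fix $\xi_0$ with $\nabla P(\xi_0)\ne0$, and rotate the coordinates so that $\nabla P(\xi_0)=(5c,0,\dots,0)$ with $c>0$. Let $P_1$ be the first order Taylor polynomial of $P$ at $\xi_0$. Let $\chi_0\in C_c^\infty(\R^n;[0,1])$ equal $1$ on the unit ball, and put
\[
p=P_1+p_0,\qquad p_0(\xi)=\chi_0((\xi-\xi_0)/r)\,(P-P_1)(\xi).
\]
For small $r$ we have
\begin{equation}\label{eq.oneway}
p=P\ \text{ on the ball }B=B(\xi_0,r),\qquad\p_1p\ge4c\ \text{ on }\R^n .
\end{equation}
Let $K=p(D)+V$. Define $\Phi_j$ by \eqref{eq.S} with $p$ in place of $P$, and set $\Phi=\Phi_J$. The recursion is local in $\xi$, so $\Phi=S$ for $\xi\in B$. Finally, put
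\[
\mathcal E=\p_t\Phi-p-V(\nabla_\xi\Phi).
\]

\begin{lemma}\label{lem.phase}
There is $t_0\ge1$ such that, for $t\ge t_0$, for every $\alpha$, and uniformly in $\xi$,
\[
\p_{\xi_1}\Phi\ge3ct,\qquad\p_\xi^\alpha\nabla_\xi\Phi=O(t),\qquad\p_\xi^\alpha\mathcal E=O(t^{-1-\nu}).
\]
\end{lemma}

\begin{proof}
Put $d_0=V(t\nabla p)$ and $d_j=V(\nabla_\xi\Phi_j)-V(\nabla_\xi\Phi_{j-1})$ for $j\ge1$. Then $\Phi_{j+1}-\Phi_j=\int_0^td_j$ and $\mathcal E=-d_J$. On bounded time intervals each $d_j$ is bounded, together with its $\xi$-derivatives. We claim that
\[
\p_\xi^\alpha d_j=O(t^{-(j+1)\mu}),\qquad 0\le j\le J .
\]
For $j=0$ this follows from \eqref{eq.oneway} and (H2). Assume it for the indices below some $j\le J$. As $J\mu<1$, we get $\p_\xi^\alpha(\Phi_i-\Phi_{i-1})=O(t^{1-i\mu})$ for $1\le i\le j$. So, for large $t$, the points of the segment joining $\nabla_\xi\Phi_{j-1}$ to $\nabla_\xi\Phi_j$ have first coordinate at least $3ct$, and their $\xi$-derivatives are $O(t)$. The mean value formula and (H2) give $\p_\xi^\alpha d_j=O(t^{-1-\mu}t^{1-j\mu})$. This proves the claim, and the lemma follows.
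\end{proof}

The group $e^{-itK}$ preserves $\Sch$, because $P_1(D)$ generates translations (up to a phase) and $p_0(D)+V$ is bounded on every $H^{a,b}$. Since $[p(D),\la x\ra^k]$ has order $(k-1,0)$, induction on $k$ gives
\begin{equation}\label{eq.mom}
\|\la x\ra^ke^{-itK}f\|=O(\la t\ra^k),\qquad f\in\Sch,\ k\in\mathbb N .
\end{equation}
By \eqref{eq.oneway}, the coordinate $x_1$ increases along every bicharacteristic of $K$. We exploit this with Kato's positive commutator argument \cite{Ka}.

\begin{lemma}\label{lem.oneway}
For $f\in\Sch$ and every $N$,
\begin{gather}
\int_0^\infty\|\la x\ra^{-\frac{1+\nu}2}e^{-itK}f\|^2dt\lesssim\|f\|^2,\label{eq.Kato}\\
\|\la x\ra\mathbf 1_{\{x_1\le2ct\}}e^{-itK}f\|=O(t^{-N})\quad\text{as }t\to+\infty.\label{eq.out}
\end{gather}
\end{lemma}

\begin{proof}
Given $k\in\R$, let $\omega>0$ be a smooth function on $\R$, equal to $y^{-(1+\nu)/2}$ for $y\ge1$ and to $|y|^k$ for $y\le-1$. For $L\ge1$ set $\omega_L=\omega(\cdot/L)$ and $\Theta(y)=\int_y^\infty\omega_L^2$. We have $|\omega'|\lesssim\omega$ and $\omega(y)\lesssim\la y-y'\ra^{k'}\omega(y')$ for some $k'>0$. Hence
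\[
\Theta(y')-\Theta(y)=(y-y')\,\omega_L(y)\omega_L(y')\big(1+O(L^{-1}\la y-y'\ra^{2k'+1})\big).
\]
The operator $p_0(D)$ is the convolution with some $h\in\Sch$, and the convolution with $ix_1h$ is $-(\p_1p_0)(D)$. Schur's test therefore gives
\[
i[p(D),\Theta(x_1)]=-\omega_L(x_1)\big((\p_1p)(D)+O(L^{-1})\big)\omega_L(x_1),
\]
with the error measured in operator norm. The same holds for all translates of $\Theta$. Fix $L$ large, and let $u=e^{-itK}f$. For $0\le\gamma\le3c$, \eqref{eq.oneway} yields
\[
\frac d{dt}(u,\Theta(x_1-\gamma t)u)\le-\frac c2\|\omega_L(x_1-\gamma t)u\|^2 .
\]
For $\gamma=0$ and $k=-(1+\nu)/2$ the function $\Theta$ is bounded, and we get \eqref{eq.Kato}. For $\gamma=3c$ and $k>0$ we get $\|\mathbf 1_{\{x_1\le2ct\}}u\|=O(t^{-k})$. Together with \eqref{eq.mom} and the Cauchy--Schwarz inequality, this gives \eqref{eq.out}.
\end{proof}

The next step adapts the time-dependent argument of \cite{Sig} and \cite[Chapter 3]{DG}.

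\begin{proposition}\label{prop.model}
If $\hat f\in C_c^\infty$, then
\begin{equation}\label{eq.Cook}
\|(K-\p_t\Phi(t,D))e^{-i\Phi(t,D)}f\|=O(t^{-1-\nu}).
\end{equation}
Moreover, $e^{i\Phi(t,D)}e^{-itK}$ converges strongly as $t\to+\infty$.
\end{proposition}

\begin{proof}
Let $\chi\in C^\infty(\R;[0,1])$ vanish on $(-\infty,1]$ and equal $1$ on $[2,\infty)$. For $t\ge t_0$ set
\[
W(t,x)=\chi(x_1/(ct))V(x),\qquad Y=x-\nabla_\xi\Phi(t,D)=e^{-i\Phi(t,D)}xe^{i\Phi(t,D)}.
\]
Then $\p_x^\alpha W=O(t^{-\nu-|\alpha|})$, the function $V-W$ is supported in $\{x_1\le2ct\}$, and $W(t,\nabla_\xi\Phi)=V(\nabla_\xi\Phi)$. Therefore
\[
K-\p_t\Phi(t,D)=\big(W(t,x)-W(t,\nabla_\xi\Phi(t,D))\big)-\mathcal E(t,D)+(V-W).
\]
By Lemmas \ref{lem.phase} and \ref{lem.Y}, for every $u\in\Sch$,
\begin{equation}\label{eq.diff}
\|(K-\p_t\Phi(t,D))u\|\lesssim t^{-1-\nu}(\|Yu\|+\|u\|)+\|\mathbf 1_{\{x_1\le2ct\}}u\| .
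\end{equation}

First take $u=e^{-i\Phi(t,D)}f$ with $\hat f\in C_c^\infty$. Then $\|Yu\|=\|xf\|$. On $\{x_1\le2ct\}$ we have $|x-\nabla_\xi\Phi|\gtrsim t+|x|$, so integration by parts gives $u=O((t+|x|)^{-N})$ there, for every $N$. This proves \eqref{eq.Cook}.

Now take $u=e^{-itK}f$ with $f\in\Sch$. We show that $\|Yu\|$ is bounded. Write
\[
i\p_tu=(p(D)+W)u+\rho,\qquad\rho=(V-W)u .
\]
By \eqref{eq.out}, $\|Y\rho\|=O(t^{-N})$ for every $N$. Put $q_j=\p_{\xi_j}\Phi$. Differentiating the definition of $\mathcal E$ in $\xi_j$, we find
\[
Z_j:=\p_tY_j+i[p(D)+W,Y_j]=-i[W,q_j(D)]-\big(\nabla_\xi q_j\cdot\nabla W(t,\nabla_\xi\Phi)+\p_{\xi_j}\mathcal E\big)(D).
\]
All the derivatives of $q_j$ are $O(t)$. The semiclassical commutator expansion in the variable $x/t$, with parameter $1/t$ (see \cite[Chapter 4]{Zw}), gives
\[
-i[W,q_j(D)]=(\nabla_\xi q_j)(D)\cdot\nabla W(t,x)+O(t^{-1-\nu})
\]
in operator norm. Thus
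\[
Z_j=(\nabla_\xi q_j)(D)\cdot\big(\nabla W(t,x)-\nabla W(t,\nabla_\xi\Phi(t,D))\big)+O(t^{-1-\nu}).
\]
Lemma \ref{lem.Y}, applied to the components of $\nabla W$, shows that $\|Z_ju\|\lesssim t^{-1-\nu}(\|Yu\|+\|u\|)$. Since $p(D)+W$ is symmetric,
\[
\frac d{dt}\|Yu\|\le\|Zu\|+\|Y\rho\|\lesssim t^{-1-\nu}(1+\|Yu\|),
\]
and $\|Yu\|$ is bounded by Gronwall's lemma. By \eqref{eq.diff} and \eqref{eq.out}, the time derivative of $e^{i\Phi(t,D)}u$ is integrable. The strong convergence follows by density.
\end{proof}

\subsection{The modified wave operators}

\begin{proof}[Proof of Theorem \ref{thm.AC}]
\emph{Existence.} Let $B$ be a ball as in Subsection \ref{sub.model}, and let $\hat f\in C_c^\infty(B)$. As $p=P$ and $\Phi=S$ on $B$,
\[
(H-\p_tS(t,D))e^{-iS(t,D)}f=(K-\p_t\Phi(t,D))e^{-i\Phi(t,D)}f .
\]
By \eqref{eq.Cook}, $e^{itH}e^{-iS(t,D)}f$ converges. These balls cover $\{\nabla P\ne0\}$, which has full measure, so such functions $f$ span a dense subspace. Hence $\Omega_+$ exists and is an isometry.

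By Lemma \ref{lem.phase}, $S(t+t',\xi)-S(t,\xi)\to t'P(\xi)$ as $t\to+\infty$, whenever $\nabla P(\xi)\neq0$. This gives the intertwining relation. Since $H_0$ is purely absolutely continuous, $\operatorname{Ran}\Omega_+\subset\mathcal H_c$.

\emph{Completeness.} By Theorem \ref{thm.LAP}(i), the vectors $\psi=\varphi(H)f$, with $\varphi\in C_c^\infty(\cO)$ and $f\in\Sch$, are dense in $\mathcal H_c$. The range of $\Omega_+$ is closed, so it suffices to show that it contains each of them. Let $\psi_t=e^{-itH}\psi$. We prove that $e^{iS(t,D)}\psi_t$ converges. If $h_+$ is its limit, then $\psi=\Omega_+h_+$.

First let $g\in C_c^\infty(B)$, with $B$ and $K$ as in Subsection \ref{sub.model}. Then $Kg(D)-g(D)H=[V,g(D)]$, and this operator has order $(-1-\nu,-N)$ for every $N$. Hence, for $h\in\Sch$,
\[
\Big|\frac d{dt}(h,e^{itK}g(D)\psi_t)\Big|\lesssim\|\la x\ra^{-\frac{1+\nu}2}e^{-itK}h\|\,\|\psi_t\|_{-\frac{1+\nu}2,\,\beta-\frac12}.
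\]
Integrate over $[t_1,t_2]$, use \eqref{eq.Kato}, and take the supremum over $\|h\|=1$. By \eqref{eq.smooth}, $e^{itK}g(D)\psi_t$ satisfies the Cauchy criterion as $t\to+\infty$. By Proposition \ref{prop.model},
\begin{equation}\label{eq.loc}
e^{iS(t,D)}g(D)\psi_t=\big(e^{i\Phi(t,D)}e^{-itK}\big)\,e^{itK}g(D)\psi_t
\end{equation}
converges. By a partition of unity, the left side of \eqref{eq.loc} converges for every $g\in C_c^\infty(\{\nabla P\ne0\})$.

It remains to remove the cutoff. Choose $\varphi_1\in C_c^\infty(\R\setminus\cT)$ equal to $1$ on the support of $\varphi$. The operator $\varphi_1(H)-\varphi_1(H_0)$ is compact by Lemma \ref{lem.unc}, and $\psi_t\to0$ weakly by Theorem \ref{thm.LAP}(ii). So $\|\psi_t-\varphi_1(H_0)\psi_t\|\to0$. For $\lambda\ge1$ let
\[
g_\lambda(\xi)=\varphi_1(P(\xi))\chi_0(\xi/\lambda),
\]
which belongs to $C_c^\infty(\{\nabla P\ne0\})$ by Remark \ref{rem.crit}. Theorem \ref{thm.LAP}(iii) gives
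\[
\limsup_{t\to+\infty}\|\psi_t-g_\lambda(D)\psi_t\|\lesssim\lambda^{-\beta}.
\]
Letting $\lambda\to\infty$, we conclude that $e^{iS(t,D)}\psi_t$ satisfies the Cauchy criterion.
\end{proof}

\section{Future perspectives}\label{sec.fut}
For elliptic symbols, completeness holds with only two derivatives of the long-range part of the potential, and the perturbation may be a differential operator \cite[Chapter XXX]{Ho}. We have not determined the least regularity needed in Theorem \ref{thm.AC}. It would also be of interest to know which coefficients of a general $P(D)$ can be perturbed. In that case the force acting on a wave is no longer bounded, and the argument of Section \ref{sec.LAP} does not apply as it stands. Finally, we do not know whether Theorem \ref{thm.LAP}(iii) holds for every $\beta$.

\appendix
\section{Auxiliary results}

\begin{lemma}\label{lem.Sch}
If $\operatorname{Im}z\ne0$, then $R(z)\Sch\subset\Sch$.
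\end{lemma}

\begin{proof}
Let $u=R(z)f$. Difference quotients in $x$ give $\p_ju=R(z)(\p_jf-(\p_jV)u)$. By induction, $R(z)$ preserves $H^\infty=\bigcap_bH^{0,b}$. If $f$ and $x_jf$ belong to $H^\infty$, difference quotients in $\xi$ give
\[
x_ju=R(z)\big(x_jf-i(\p_jP)(D)u\big).
\]
By induction on $l$, $R(z)$ preserves $\{f:x^\alpha f\in H^\infty\text{ for }|\alpha|\le l\}$ for every $l$.
\end{proof}

\begin{lemma}\label{lem.comm}
Let $w=w(x)$ have order $(-\theta,0)$ with $\theta>0$, and let $v$ be a Lipschitz vector field. Then $[w,v(D)\cdot x]$, defined on $\Sch$, extends to an operator on $L^2$ of norm at most $C_w\operatorname{Lip}(v)$.
\end{lemma}

\begin{proof}
We have
\[
[w,v_j(D)x_j]=[x_jw,v_j(D)]-iw\,(\p_jv_j)(D),
\]
and the last term is bounded. Decompose $x_jw=\sum_{k\ge0}a_k$ with a dyadic partition of unity. The functions $2^{-k(1-\theta)}a_k(2^k\cdot)$ are bounded in $C_c^\infty$, so
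\[
\int|\zeta||\hat a_k(\zeta)|\,d\zeta\lesssim2^{-k\theta}.
\]
On the Fourier side, $[a_k,v_j(D)]$ has kernel $(2\pi)^{-n}\hat a_k(\xi-\eta)(v_j(\eta)-v_j(\xi))$. By Schur's test its norm is $\lesssim2^{-k\theta}\operatorname{Lip}(v)$. These bounds are summable, and the series converges to $[x_jw,v_j(D)]$ as a form on $\Sch$.
\end{proof}

\begin{lemma}\label{lem.Y}
Let $t\ge1$. Suppose that $\p_\xi^\alpha\nabla_\xi\Phi=O(t)$ and $\p_x^\alpha w=O(t^{-a-|\alpha|})$ for all $\alpha$, uniformly in $\xi$ and $x$. If $Y=x-\nabla_\xi\Phi(t,D)$, then
\[
\big\|\big(w(t,x)-w(t,\nabla_\xi\Phi(t,D))\big)u\big\|\lesssim t^{-a-1}(\|Yu\|+\|u\|),\qquad u\in\Sch .
\]
\end{lemma}

\begin{proof}
Let $b_j(x,\xi)=\int_0^1(\p_jw)(t,\tau x+(1-\tau)\nabla_\xi\Phi)\,d\tau$. Then
\[
w(t,x)-w(t,\nabla_\xi\Phi(t,D))=\sum_j\Op\big(b_j\,(x_j-\p_{\xi_j}\Phi)\big)=\sum_j\big(\Op(b_j)Y_j+i\Op(\p_{\xi_j}b_j)\big).
\]
The symbols $b_j$ and all their derivatives are $O(t^{-a-1})$. The Calder\'on--Vaillancourt theorem gives the claim.
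\end{proof}

\begin{thebibliography}{99}
\bibitem{AH} S. Agmon and L. H\"ormander, \emph{Asymptotic properties of solutions of differential equations with simple characteristics}, J. Analyse Math. 30 (1976).
\bibitem{ABG} W. O. Amrein, A. Boutet de Monvel and V. Georgescu, \emph{$C_0$-Groups, Commutator Methods and Spectral Theory of $N$-Body Hamiltonians}, Birkh\"auser, 1996.
\bibitem{BCR} J. Bochnak, M. Coste and M.-F. Roy, \emph{Real Algebraic Geometry}, Springer, 1998.
\bibitem{BG} Yu. A. Brudnyi and M. I. Ganzburg, \emph{On an extremal problem for polynomials in $n$ variables}, Math. USSR Izv. 7 (1973).
\bibitem{BM} V. S. Buslaev and V. B. Matveev, \emph{Wave operators for the Schr\"odinger equation with a slowly decreasing potential}, Theoret. Math. Phys. 2 (1970).
\bibitem{DG} J. Derezi\'nski and C. G\'erard, \emph{Scattering Theory of Classical and Quantum $N$-Particle Systems}, Springer, 1997.
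\bibitem{Do} J. D. Dollard, \emph{Asymptotic convergence and the Coulomb interaction}, J. Math. Phys. 5 (1964).
\bibitem{vdD} L. van den Dries, \emph{Tame Topology and O-minimal Structures}, Cambridge University Press, 1998.
\bibitem{FS} C. Fefferman and P. Shvartsman, \emph{Sharp finiteness principles for Lipschitz selections}, Geom. Funct. Anal. 28 (2018).
\bibitem{GN} C. G\'erard and F. Nier, \emph{The Mourre theory for analytically fibered operators}, J. Funct. Anal. 152 (1998).
\bibitem{H76} L. H\"ormander, \emph{The existence of wave operators in scattering theory}, Math. Z. 146 (1976).
\bibitem{Ho} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators II--IV}, Springer, 1983--1985.
\bibitem{Ka} T. Kato, \emph{Smooth operators and commutators}, Studia Math. 31 (1968).
\bibitem{KOS} K. Kurdyka, P. Orro and S. Simon, \emph{Semialgebraic Sard theorem for generalized critical values}, J. Differential Geom. 56 (2000).
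\bibitem{La} R. Lavine, \emph{Absolute continuity of positive spectrum for Schr\"odinger operators with long-range potentials}, J. Funct. Anal. 12 (1973).
\bibitem{Mos} T. Mostowski, \emph{Lipschitz equisingularity}, Dissertationes Math. 243 (1985).
\bibitem{Mo} E. Mourre, \emph{Absence of singular continuous spectrum for certain self-adjoint operators}, Comm. Math. Phys. 78 (1981).
\bibitem{Mu84} Pl. Muthuramalingam, \emph{Spectral properties of vaguely elliptic pseudo-differential operators with momentum-dependent long-range potentials using time-dependent scattering theory}, J. Math. Phys. 25 (1984).
\bibitem{Mu92} Pl. Muthuramalingam, \emph{Bound states for momentum and asymptotic completeness in $L^2(\R^n)$, I}, Rev. Roumaine Math. Pures Appl. 37 (1992).
\bibitem{Mu94} Pl. Muthuramalingam, \emph{A conjecture for some partial differential operators on $L^2(\R^n)$}, Proc. Indian Acad. Sci. Math. Sci. 104 (1994).
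\bibitem{Sig} I. M. Sigal, \emph{On long-range scattering}, Duke Math. J. 60 (1990).
\bibitem{Sim} B. Simon, \emph{Phase space analysis of simple scattering systems: extensions of some work of Enss}, Duke Math. J. 46 (1979).
\bibitem{Ta} Y. Tadano, \emph{Long-range scattering for discrete Schr\"odinger operators}, Ann. Henri Poincar\'e 20 (2019).
\bibitem{Zw} M. Zworski, \emph{Semiclassical Analysis}, American Mathematical Society, 2012.
\end{thebibliography}

\end{document}
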